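# Ergodicity and diffusion for analytic standard-like maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct trigonometric polynomial kicks, with any prescribed non-integer mean, for which the standard-like map is Bernoulli with respect to area and the rescaled momentum converges to a Brownian motion. As a consequence, there is a real-analytic exact twist map of the cylinder which is conservative, ergodic and diffusive.

## 1. Introduction and results

The usual account of Fermi acceleration treats the phases of successive kicks as random. The velocity then performs a random walk and the energy grows linearly. Smoothness works against this picture. Close to integrability, invariant curves confine the motion. Far from it, elliptic islands keep appearing [Du], and some of them accelerate ballistically. One would like to know whether a smooth kicked system can be ergodic and diffusive at all. We show that it can.

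Let $\mathbb T=\mathbb R/\mathbb Z$ and let $m$ denote area. For a *kick* $\varphi:\mathbb T\to\mathbb R$ define
$$F(x,y)=(x+y,\ y+\varphi(x+y)).\tag{1.1}$$
This map acts on the cylinder $\mathbb T\times\mathbb R$ and on $\mathbb T^2$. We write $(x_n,y_n)=F^n(x_0,y_0)$. The mean $\mu$ of $\varphi$ plays the role of a constant field. For a sinusoidal kick, (1.1) is the Chirikov standard map. Up to scaling, it is the case $\gamma=1$ of the bouncing ball maps $(x,y)\mapsto(x+y^\gamma,\,y+2A\cos(x+y^\gamma))$. We recall the results closest to ours.

**Theorem 1.1** (Dolgopyat [Do] for $\gamma>5$, De Simoi [DS]). *If $\gamma>2$, the escaping orbits of the bouncing ball map form a null set.*

In [DS] this conservativity is proposed as the first step towards ergodic and statistical properties. For $\gamma=1$, Sinai's entropy problem at large parameters was solved in recent preprints.

**Theorem 1.2** (OpenAI [O], Slijepčević [S]). *For $\varphi=k\sin2\pi x$ with $k$ large, $F$ has positive metric entropy.*

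This gives neither ergodicity nor diffusion. The central limit theorem of [BDZ] concerns finite times, in the limit $k\to\infty$. Much more is known if the kick has corners or jumps [W, CG, M].

**Theorem 1.3** (Cerbelli–Giona [CG], MacKay [M]). *If $\varphi$ is the tent function with slopes $\pm2$ and range $[0,1]$, then $F$ is a mixing pseudo-Anosov homeomorphism. It gives rise to an exact, piecewise affine, diffusive map of the cylinder.*

Pseudo-Anosov maps have smooth and analytic ergodic models [GK, G], but those constructions keep neither the form (1.1) nor the twist. The smooth examples of [Pr, L] are homotopic to Anosov maps and do not lift to twist maps of the cylinder. To our knowledge, no smooth kick $\mathbb T\to\mathbb R$ was known to make (1.1) ergodic or diffusive.

**Main Theorem.** *For every $\mu\in\mathbb R\setminus\mathbb Z$ there is a trigonometric polynomial $\varphi$ of mean $\mu$ such that:*

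*(a) $F$ is Bernoulli on $(\mathbb T^2,m)$ and has a positive Lyapunov exponent. In particular it has no elliptic islands.*

*(b) There is $\sigma>0$ such that, for every absolutely continuous initial distribution, the process $n^{-1/2}(y_{\lfloor nt\rfloor}-y_0-\mu nt)$ converges in law to a Brownian motion of variance $\sigma^2t$.*

For $\mu=1/2$ the field disappears in an accelerated frame, as in [M]. This produces systems with no bias.

**Corollary 1.4.** *There is a trigonometric polynomial $\psi$ of mean zero with the following property. Consider the rotor which is kicked at integer times, alternately by $\psi(q)$ and by $\psi(q+1/4)$. Its period map is conservative and ergodic on the whole cylinder, and its momentum satisfies (b) with $\mu=0$.*

Thus almost every orbit of this rotor is unbounded, almost none escapes, and the energy grows linearly in distribution.

**Corollary 1.5.** *There is a real-analytic exact area-preserving monotone twist map of the cylinder, commuting with the unit vertical translation, which is conservative, ergodic and satisfies (b) with $\mu=0$.*

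We do not treat a single kick of mean zero, and in particular we say nothing about the sine. Our examples have finitely many degenerate periodic orbits, so they are not generic. For $1/4<\mu<3/4$ the conclusions persist under $C^3$-small smooth perturbations subject to nine linear conditions.

We start from the map of Theorem 1.3. Rounding a corner of the tent forces the trace of $DF$ through the elliptic range along a whole circle, and one expects tangencies and islands. We round it at several scales, in such a way that every limit of the linearized equation can be analyzed by hand. Hyperbolicity then follows from the absence of bounded solutions, an idea which goes back to Mañé [Ma]. The use of an involution in §2.1 is inspired by McMillan [Mc]. Theorems 1.1–1.3 are not used in the proofs.

## 2. Proof of our Main Theorem

Put $g(x)=2x+\varphi(x)$. In the coordinates $(x_0,x_1)$ on $\mathbb T^2$, orbits and tangent vectors satisfy
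$$x_{n+1}+x_{n-1}=g(x_n)\bmod 1,\qquad \xi_{n+1}+\xi_{n-1}=v_n\xi_n,\qquad v_n=g'(x_n).\tag{2.1}$$
We call $(v_n)$ the *potential* of the orbit. We assume $1/4<\mu<3/4$; the general case will follow by passing to a cover. The letters $C,c$ denote positive constants.

### 2.1. The kick

Fix a convex function $h:\mathbb R\to\mathbb R$ such that, with $S=h(1)$:

- $h$ is smooth on $(-S,1)$, with $h(0)=0$, $h'(0)=1$, $h''(0)>0$, and $h'=4/3$ on $[1/10,1)$;
- $-h$ is an involution of $[-S,1]$;
- $h=-1$ on $(-\infty,-S]$ and $h'=4$ on $(1,\infty)$.

To obtain the graph of $-h$ on $[-S,1]$, take a smooth concave curve through the origin, symmetric in the diagonal, which away from the origin is straight with slopes $-3/4$ and $-4/3$. Note that $1.3\le S\le4/3$ and
$$h'(u)\,h'(-h(u))=1,\qquad 3/4\le h'(u)\le4/3\qquad(-S<u<1).\tag{2.2}$$
We write $\partial h(u)$ for the closed interval between the one-sided derivatives.

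We now smooth the two corners of $h$. Fix a smooth nondecreasing $\beta$ with $\beta(0)=0$ and $\beta'(0)>0$, equal to $-2/3$ on $(-\infty,-1]$ and to $2$ on $[1,\infty)$. For small $\varepsilon>0$ let $\rho=\varepsilon^{1/\varepsilon}$ and define
$$e_\varepsilon(0)=0,\qquad e_\varepsilon'(w)=\beta(w/\rho)\,(w^2+\rho^2)^{\varepsilon/2}.$$
Choose a smooth $h_\varepsilon$ such that:

- $h_\varepsilon=h$ outside $[-S-\varepsilon,-S+\varepsilon]\cup[1/2,3/2]$, and $h_\varepsilon$ is convex on the first interval;
- $h_\varepsilon(1+w)=S+2w+e_\varepsilon(w)$ for $|w|\le1/4$;
- $h_\varepsilon\to h$ in $C^1$ on $\{1/4\le|u-1|\le1/2\}$ as $\varepsilon\to0$.

Then $h_\varepsilon\to h$ uniformly. If $u_\varepsilon\to u$, every limit point of $h_\varepsilon'(u_\varepsilon)$ lies in $\partial h(u)$.

Fix a smooth $f:\mathbb T\to\mathbb R$ supported in $(1/4,3/4)$, with $f'>-2$ and $\int f=\mu-1/2$. Take a small $d>0$ such that $f$ vanishes within $2d$ of $\pm1/4$. Fix a smooth $\chi$ on $[0,1/2]$ which vanishes near $1/4$, is monotone on $[0,1/4]$, equals $S/2$ on $[0,1/4-d]$, and equals $1+S/2$ on $[1/4+d,1/2]$. Put
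$$b=\frac{1-\varepsilon(2-S)}4,\qquad g_\varepsilon(x)=1-2b+\varepsilon h_\varepsilon\Big(\frac{x-b}\varepsilon\Big)+\varepsilon\chi(x)\quad(0\le x\le\tfrac12).$$
This function is affine near both endpoints, with $g_\varepsilon(0)=1/2$ and $g_\varepsilon(1/2)=3/2$. It therefore extends smoothly by $g_\varepsilon(-x)=1-g_\varepsilon(x)$ and $g_\varepsilon(x+1)=g_\varepsilon(x)+2$. The kick
$$\varphi_\varepsilon(x)=g_\varepsilon(x)-2x+f(x)$$
has mean $\mu$.

Let $\Sigma$ consist of the two fixed points $x_n\equiv\pm(b+\varepsilon)$ and of the period two orbit $x_n=\pm(-1)^nb$. Near $\Sigma$, equation (2.1) reads
$$w_{n+1}+w_{n-1}=h_\varepsilon(1+w_n)-S,\qquad x_n=\pm(b+\varepsilon+\varepsilon w_n),\tag{2.3}$$
$$u_{n+1}+u_{n-1}=-h_\varepsilon(u_n),\qquad x_n=\pm(-1)^n(b+\varepsilon u_n).\tag{2.4}$$

Call a smooth kick $\varphi$ *admissible* if $\|\varphi-\varphi_\varepsilon\|_{C^3}<\delta_\varepsilon$, and $\varphi-\varphi_\varepsilon$ has mean zero and vanishes with its first derivative at $\pm b$ and $\pm(b+\varepsilon)$. We take $\delta_\varepsilon\le\varepsilon^2$ so small that the perturbation changes $e_\varepsilon'$ by a factor between $1-\varepsilon$ and $1+\varepsilon$. This is possible because the only zero of $e_\varepsilon'$ is simple. Such perturbations do not affect any of the limits $\varepsilon\to0$ below, so we omit them from the notation. There are admissible trigonometric polynomials, since we have imposed only finitely many linear conditions.

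### 2.2. Hyperbolicity

Orbits slow down near $\Sigma$. We measure their speed by a continuous function $\omega:M\to(0,1]$, where $M=\mathbb T^2\setminus\Sigma$.

- Near the period two orbit, $\omega=\min(1,|u_0|+|u_1|)$.
- Near a fixed point, $\omega=\min(1,\sqrt{e_\varepsilon'(r)})$, where $r>0$ is the least number with $|w_0|\le r$ and $|w_1-w_0|\le r\sqrt{e_\varepsilon'(r)}$.
- Elsewhere $\omega=1$.

The *intrinsic time* is $t(z,n)=\sum_{0\le j<n}\omega(F^jz)$ for $n\ge0$, and $t(z,n)=t(F^nz,-n)$ for $n<0$. Define
$$\|\xi\|^2=\varpi\,\xi_0^2+\varpi^{-1}(\xi_1-\xi_0)^2,$$
where $\varpi=\omega$ near the fixed points and $\varpi=1$ elsewhere. The area form of this metric is $m$.

Near a fixed point, one iterate changes $r$, $\omega$ and $\|\xi\|$ by factors $1+O(\omega)$. Here we use that $re_\varepsilon''(r)/e_\varepsilon'(r)$ and $e_\varepsilon'(-r)/e_\varepsilon'(r)$ are bounded. Near the period two orbit, six iterates change $\omega$ and $\|\xi\|$ by such factors. Consequently $t(z,n)\to\infty$ as $n\to\pm\infty$. Over a bounded intrinsic time, $\omega$ and $\|\xi\|$ change by factors which are bounded uniformly in $\varepsilon$.

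The following is our principal technical result. It is proved in Section 3.

**Proposition 2.1.** *Let $\varepsilon$ be small and $\varphi$ admissible. There is a continuous invariant splitting $TM=E^u\oplus E^s$, with angle bounded below, such that*
$$\|DF^n(z)\xi\|\ge c\,e^{c\,t(z,n)}\|\xi\|\tag{2.5}$$
*for $\xi\in E^u$, $n\ge0$, and for $\xi\in E^s$, $n\le0$.*

Fix such a map. Let $R=\omega^{5/2}$ near the fixed points and $R=\omega$ elsewhere. Put $|\xi|_*=\|\xi\|/R$, and let $d_*$ be the associated distance. The next lemma is proved in Section 4.

**Lemma 2.2.** *Estimate (2.5) also holds for $|\cdot|_*$. In affine charts of a small fixed $*$-radius, the maps $F^n$ with $t(z,n)\le2$ are uniformly bounded in $C^2$.*

In these charts and in intrinsic time, the dynamics is thus a uniformly hyperbolic sequence of uniformly $C^2$ maps. The Hadamard–Perron theorem and the usual distortion estimates apply [KH, BP]. Every point of $M$ has local stable and unstable curves of fixed $*$-length, and these form two transverse continuous foliations. Backward iterates have bounded distortion on local unstable curves, and local holonomies have Hölder Jacobians bounded away from $0$ and $\infty$.

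In a chart, Euclidean distance is at most $C\omega\,d_*$. Hence, if $z'$ lies on the local stable curve of $z$,
$$\sum_{n\ge0}\operatorname{dist}(F^nz,F^nz')\le C\sum_{n\ge0}\omega(F^nz)e^{-c\,t(z,n)}d_*(z,z')\le C\,d_*(z,z').\tag{2.6}$$
The same holds backwards along unstable curves.

### 2.3. Ergodicity and inducing

Almost surely $t(z,n)/n$ has a positive limit. By (2.5) and recurrence, the Lyapunov exponent is positive almost everywhere. By Hopf's argument, Birkhoff averages of a continuous function under any power of $F$ are almost everywhere constant in each product neighborhood. Since $M$ is connected, all powers of $F$ are ergodic. By Pesin's theorem [P], a totally ergodic hyperbolic smooth measure is Bernoulli. This proves (a) for $1/4<\mu<3/4$.

Periodic points are dense, by Katok's closing lemma [K]. Choose a small rectangle $\Pi\subset M$ bounded by the stable and unstable curves of two periodic points, which sit at opposite corners. Let $T$ be a large multiple of twice their periods. Then $F^T$ maps each stable side into itself, and $F^{-T}$ maps each unstable side into itself; this is a nice domain in the sense of [CLP].

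Let $\tau$ be the first return time to $\Pi$ which is a multiple of $T$, and put $\hat F=F^\tau$. Forward $F^T$-images of the stable sides and backward $F^T$-images of the unstable sides never enter the interior of $\Pi$. So $\Pi$ splits, mod $0$, into full stable strips on which $\tau$ is constant, and $\hat F$ maps each of them onto a full unstable strip. For $T$ large these branches are uniformly hyperbolic, with bounded distortion. In other words, $\hat F$ is the base of a Young tower [Y]. In Section 4 we prove the following.

**Proposition 2.3.** *The return time $\tau$ belongs to $L^2(\Pi,m)$.*

*Proof of the Main Theorem.* Let $\Phi=\sum_{0\le n<\tau}(\varphi(x_n)-\mu)$. It has mean zero and belongs to $L^2$. By (2.6) it is uniformly Lipschitz along stable curves. On an unstable curve in one strip, $|\Phi(z)-\Phi(z')|\le C\operatorname{dist}(\hat Fz,\hat Fz')$.

Such an observable satisfies the weak invariance principle for $\hat F$, with zero variance only if it is a measurable coboundary. Since $\tau\in L^2$, the invariance principle passes to $F$. See [MV] for both facts. It then holds for every absolutely continuous initial law [Z].

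Suppose $\sigma=0$. Then $\sum_{0\le n<T}(\varphi(x_n)-\mu)=U\circ F^T-U$ for a measurable $U$ on $\mathbb T^2$. By Lusin's theorem, the ergodic theorem and (2.6), the oscillation of $U$ on local stable and unstable curves is essentially bounded. By the product structure, $U$ is essentially bounded on compact subsets of $M$.

On the other hand, by ergodicity, there are sets of positive measure of orbit segments which begin and end in a fixed compact subset of $M$ and in between stay arbitrarily long near the fixed point $b+\varepsilon$. There $\varphi$ is close to $0$, so the sums of $\varphi-\mu$ along these segments are unbounded. This contradiction proves (b).

Finally let $\mu\notin\mathbb Z$ be arbitrary. Choose integers $\ell\ge1$ and $k$ with $\ell\mu-k\in(1/4,3/4)$, and let $\varphi$ be a kick constructed above with this mean. The kick $(\varphi(\ell x)+k)/\ell$ has mean $\mu$, and its map covers $F$ through $(x,y)\mapsto(\ell x,\ell y)$. Statement (b) follows at once. The foliations lift and the preimage of $M$ is connected, so the proof of (a) applies unchanged. ∎

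*Proof of Corollary 1.4.* Take $\mu=1/2$ and $\psi=\varphi-1/2$. The positions $q_n=x_n-n^2/4$ satisfy
$$q_{n+1}-2q_n+q_{n-1}=\psi(q_n+n^2/4),$$
and $n^2/4$ is alternately $0$ and $1/4$ modulo $1$. The momentum is $y_n-(2n+1)/4$, so it satisfies the invariance principle.

Up to a vertical translation, the period map is $G=F^2-(0,1)$. This is a $\mathbb Z$-extension of the ergodic map $F^2$ of $\mathbb T^2$ by a bounded cocycle of mean zero, so it is conservative [A]. For a conservative map, invariant functions are almost everywhere constant along stable and unstable leaves [Co]. They are therefore locally constant on the complement of a discrete set, hence constant. ∎

Corollary 1.5 is proved in the Appendix.

## 3. Absence of bounded solutions

### 3.1. Reduction to limit equations

We use the following standard dichotomy [DFLY]. A continuous $SL(2,\mathbb R)$ cocycle over a homeomorphism of a compact metric space either is uniformly hyperbolic, or has a nonzero vector with a bounded two-sided orbit.

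Cut the orbits in $M$, in all possible ways, into blocks of intrinsic length between $1$ and $2$. In orthonormal frames, the derivatives along blocks lie in a compact subset of $SL(2,\mathbb R)$ independent of $\varepsilon$. Apply the dichotomy to the shift on the closure of the set of matrix sequences so obtained. The first alternative gives Proposition 2.1. The splitting is continuous because its directions are characterized by one-sided boundedness.

Suppose instead that the second alternative holds for a sequence $\varepsilon\to0$. Shift the bounded orbit to a place where its norm exceeds half its supremum. We obtain points $z_\varepsilon\in M$ and unit vectors $\xi$ with
$$\|DF^n(z_\varepsilon)\xi\|\le C\quad\text{whenever } t(z_\varepsilon,n)\le1/\varepsilon.\tag{3.1}$$
Along a subsequence, one of the following occurs.

1. $\operatorname{dist}(z_\varepsilon,\Sigma)/\varepsilon\to\infty$.
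2. In (2.4), $(u_0,u_1)\to0$.
3. In (2.4), $(u_0,u_1)$ has a finite nonzero limit.
4. In (2.3), $(w_0,w_1)$ has a finite nonzero limit.
5. In (2.3), $(w_0,w_1)\to0$, but $\omega(z_\varepsilon)$ has a positive limit.
6. In (2.3), $(w_0,w_1)\to0$ and $\omega(z_\varepsilon)\to0$.

In each case, after passing to further subsequences, (3.1) yields a nonzero bounded solution of a limit equation. We show that there is none.

### 3.2. Away from the singular orbits: case 1

Represent $x_n$ in $[-1/2,1/2]$ and write $|x_n|=b+\varepsilon u_n$. Say that the site $n$ has type A, B or C according as $u_n$ tends to $+\infty$, to $-\infty$, or to a finite limit. At type A the limit potential is at least $K:=\min(4+f')>2$. At type B it is $0$. At type C it lies in $\partial h(\lim u_n)$.

The distance to $\Sigma$ changes by a bounded factor in one step, so no two consecutive sites have type C. If $n$ has type B or C, then $g(x_n)=1/2+O(\varepsilon)$, and hence $u_{n-1}+u_{n+1}=O(1)$. Its neighbors therefore have types A and B, or both have type C. It follows that every maximal string without A is BB or CBC.

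Consider a string CBC centered at $n$. Let $u,u'$ be the limits of $u_{n\pm1}$, and let $v,v'$ be the potentials there. We have $g(x_n)=1/2\pm\varepsilon(\chi(|x_n|)-S/2)$, and $x_{n-1},x_{n+1}$ are close to the same corner. Thus
$$u+u'=1-S/2+\eta,\qquad|\eta|\le S/2.$$
Either both $u,u'$ exceed $-S$, or one of them is at least $1$. In both cases $v+v'\ge4/3$. We can say more.

- If $|x_n|\le1/4-d$, then $\eta=0$ and $u+u'\ge1/3$. This gives $v+v'\ge4/3+3/4>2$.
- Otherwise the two flanking A sites are within $d+O(\varepsilon)$ of a corner, and their potential is $4$.

The transfer matrices $A(v)=\begin{pmatrix}v&-1\\1&0\end{pmatrix}$ satisfy
$$A(0)^2=-I,\qquad A(v')A(0)A(v)=-A(v+v').$$
Up to signs we may thus delete each BB and replace each CBC by a single site. The new potential is at least $K'=\min(K,25/12)>2$, except at some *weak* sites. At a weak site it is at least $4/3$, and both neighbors have potential $4$.

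Let $\xi$ be a bounded solution, and let $N$ be the supremum of $|\xi|$ over sites which are not weak. At weak sites $|\xi|\le3N/2$. Hence $N\le\max(2/K',3/4)\,N$, and $\xi=0$.

### 3.3. Close to the period two orbit: case 2

Here $u_{n+1}+u_n+u_{n-1}=-\kappa_nu_n^2+O(u_n^3)$, where $\kappa_n$ depends only on the parity of $n$ and is close to $h''(0)/2$. Hence
$$u_{n+6}-u_n=(\kappa_0+\kappa_1)(u_{n+1}^2-u_{n+2}^2)+O(\omega^3).$$
Divide $u$ by $\omega(z_\varepsilon)$ and multiply time by it. Up to a constant factor in time, the pairs $(u_{6j},u_{6j+1})$ converge to a nonzero solution of
$$\dot P=-P(P+2Q),\qquad\dot Q=Q(2P+Q).$$
The Hamiltonian $PQ(P+Q)$ has three distinct real linear factors. In a suitable complex linear coordinate, the system and its linearization are therefore
$$\dot Z=\bar Z^2,\qquad\dot\zeta=2\bar Z\bar\zeta.\tag{3.2}$$
Put $J=\operatorname{Re}(Z\zeta^2)/|Z|$. Since $\frac d{dt}\operatorname{Re}(Z\zeta^2)=4|Z\zeta|^2+\operatorname{Re}(\bar Z^2\zeta^2)$, we get
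$$\dot J\ge2|Z||\zeta|^2\ge2|Z||J|.$$
The integral $\int|Z|\,dt$ diverges at both ends of the maximal interval of existence. So if $\zeta\ne0$, then $J$, and with it $\zeta$, is unbounded.

### 3.4. The profile around the period two orbit: case 3

Multiply $\xi_n$ by $(-1)^n$. The limit equations are
$$u_{n+1}+u_{n-1}=-h(u_n),\qquad(H\xi)_n:=\xi_{n+1}+\xi_{n-1}+v_n\xi_n=0,$$
with $u\not\equiv0$ and $v_n\in\partial h(u_n)$. Call $n$ *positive* if $u_n>0$, and *negative* otherwise. Then $v_n>1$ at positive sites and $0\le v_n\le1$ at negative ones. By the recurrence, three consecutive sites are never of the same kind. So each site is isolated or belongs to a pair.

Let $n$ be an isolated negative site. Then $s=u_{n-1}+u_{n+1}=-h(u_n)$ lies in $(0,1]$, and $h(s)\le-u_n$. Therefore $u_{n\pm2}=-u_n-h(u_{n\pm1})>0$, so $n$ is flanked by two positive pairs. Since $u_{n\pm1}<s$, convexity and (2.2) give
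$$v_n\le1/\max(v_{n-1},v_{n+1}).\tag{3.3}$$

Write the bounded solution as $\xi=\psi+\zeta$, where
$$\zeta=\sum_{n\text{ isolated negative}}\xi_n\Big(\delta_n-\frac{\delta_{n-1}}{2v_{n-1}}-\frac{\delta_{n+1}}{2v_{n+1}}\Big).$$
Then $\psi$ vanishes at isolated negative sites, and $H\psi=-H\zeta$ vanishes on negative pairs. Since $H$ is symmetric and $H\xi=0$,
$$\sum\psi_n(H\psi)_n-\sum\zeta_n(H\zeta)_n=\text{boundary terms}\tag{3.4}$$
on every finite interval. The boundary terms are bounded by $C|\xi|^2$ near its ends. We now write the left side as a sum of nonnegative local terms.

*The terms in $\zeta$.* An isolated negative site contributes $\xi_n^2(v_n-1/v_{n-1}-1/v_{n+1})$. Consider a positive pair with potentials $\alpha,\alpha'$. Let $X,X'$ be the values of $\xi$ at the adjacent isolated negative sites, or $0$ where there is no such site. The pair contributes
$$\frac{X^2}{4\alpha}+\frac{X'^2}{4\alpha'}+\frac{XX'}{2\alpha\alpha'}\le\frac{1+(\alpha\alpha')^{-1/2}}4\Big(\frac{X^2}\alpha+\frac{X'^2}{\alpha'}\Big).$$
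The factor on the right is less than $1/2$. By (3.3), the total is bounded above by a sum of strictly negative multiples of the $\xi_n^2$.

*The terms in $\psi$.* Consider a negative pair with its two positive neighbors. Let the values of $u$ be $a,-p,-p',a'$, so that
$$a=p'-h(-p),\qquad a'=p-h(-p').$$
Let $\alpha,\alpha'$ be the potentials on the pair; then $\alpha\alpha'<1$. Let $X,X'$ be the values of $\psi$ at the two neighbors. Solving $H\psi=0$ on the pair, we find that the pair and its bonds contribute
$$E=\frac{\alpha'X^2+\alpha X'^2-2XX'}{1-\alpha\alpha'}\ge-X^2-X'^2.$$
If $\alpha>0$, we also have
$$E+\frac{X^2}\alpha=\frac{(X-\alpha X')^2}{\alpha(1-\alpha\alpha')},\tag{3.5}$$
and symmetrically if $\alpha'>0$.

Add to $E$ half of the diagonal term $v\psi^2$ of each neighbor which is isolated or has $u>1$. We claim that the result is positive definite in $(X,X')$.

- If $a,a'>1$, we have added $2X^2+2X'^2$, and the claim is clear.
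- If $a\le1<a'$, then $p'\le1<S$, so $\alpha'\ge3/4$. We have added at least $2X'^2$, and the symmetric form of (3.5) applies. The case $a'\le1<a$ is the same.
- If $a,a'\le1$, then $p,p'<S$. From $a\ge-h(-p)$ we get $h(a)\ge p$, so the left neighbor is isolated. By (2.2) its potential is at least $1/\alpha$. The same holds on the right. Average the two forms of (3.5); their null directions differ because $\alpha\alpha'<1$.

Each isolated positive site lies between two negative pairs, so its diagonal term has been used exactly. On a positive pair there remains $k\psi_n^2+2\psi_n\psi_{n+1}+k'\psi_{n+1}^2$ with $k,k'>1$, which is positive definite.

*Conclusion.* These local terms control $\xi$, uniformly wherever $|u_n|+|u_{n+1}|$ is bounded below. Since $\xi$ is bounded, (3.4) shows that their sum converges.

If $u_n\not\to0$ as $n\to+\infty$, it follows that $(\xi_n,\xi_{n+1})\to0$ along a subsequence. If $u_n\to0$, then $\xi_n\to0$, since otherwise rescaling would give a nonzero bounded solution of (3.2). The same holds as $n\to-\infty$. So the boundary terms in (3.4) tend to zero along suitable intervals. All local terms therefore vanish, and $\xi=0$.

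### 3.5. Discrete limits at the fixed points: cases 4 and 5

In both cases we obtain $w\not\equiv0$ with
$$w_{n+1}+w_{n-1}=q(w_n),\qquad\xi_{n+1}+\xi_{n-1}=v_n\xi_n,\qquad v_n\in\partial q(w_n).$$
In case 4, $q(w)=h(1+w)-S$, and we set $\alpha=1$.

In case 5 we divide $w$ by $r=r(z_\varepsilon)$. Since $\rho^\varepsilon\to0$ and $\omega\not\to0$, we have $r/\rho\to\infty$ and $r^\varepsilon\to\alpha\in(0,1]$. Then $q$ is linear on each half-line, with slopes $2-2\alpha/3$ and $2+2\alpha$.

Define $\theta\in(0,\pi/2)$ and $\lambda>1$ by $2\cos\theta=2-2\alpha/3$ and $\lambda+\lambda^{-1}=2+2\alpha$. In both cases $q$ is convex and $q(0)=0$. For $w>0$ it has slope $2+2\alpha$, and for $w\le0$ it satisfies $2w\cos\theta\le q(w)\le0$.

The sequence $w$ is convex, so $I=\{n:w_n\le0\}$ is an interval. If $I$ is empty, the potential is a constant greater than $2$ and we are done. Otherwise $I$ has at least two elements. Suppose it contains $1,\dots,N$ with $N\ge3$. Multiply $w_{n+1}+w_{n-1}\ge2w_n\cos\theta$ by $\sin\frac{\pi(n-1)}{N-1}$ and sum over $1<n<N$. This gives
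$$(N-1)\theta\le\pi.\tag{3.6}$$
So $I$ is finite, say $I=\{1,\dots,N\}$.

Outside $I$ a bounded solution decays like $\lambda^{-|n|}$. Its restriction to $I$ therefore lies in the kernel of
$$Q(\xi)=\sum_{n=1}^Nv_n\xi_n^2-2\sum_{n=1}^{N-1}\xi_n\xi_{n+1}-\lambda^{-1}(\xi_1^2+\xi_N^2).$$
We must show that $Q$ is nondegenerate. By convexity $v_nw_n\ge q(w_n)$, so
$$Q(w)\le w_0w_1+w_Nw_{N+1}-\lambda^{-1}(w_1^2+w_N^2)\le0.$$
Equality forces $w_1=0$, and then $w|_I$ is not in the kernel because $w_2\ne0$. Thus $Q$ has a negative eigenvalue. It suffices to show that its second eigenvalue is positive.

*Case 5.* We have $Q\ge Q_0$, where $Q_0$ has constant potential $2\cos\theta$. The second eigenvector $\eta$ of the Jacobi matrix $Q_0$ changes sign exactly once. By symmetry it is odd, and we take it positive on the right half of $I$. By (3.6), the vector $\zeta_n=\sin\theta(n-\frac{N+1}2)$ has the same signs, and $\zeta_{N+1}\ge\zeta_N\cos\theta$. Also $\cos\theta=1-\alpha/3>(1+2\alpha)^{-1}\ge\lambda^{-1}$. Hence
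$$\langle Q_0\eta,\zeta\rangle=2\eta_N(\zeta_{N+1}-\lambda^{-1}\zeta_N)>0,$$
and the second eigenvalue is positive.

*Case 4.* Now $\cos\theta=2/3$, so $N\le4$. Moreover $\lambda^{-1}=2-\sqrt3<0.27$ and $v_n\ge0$.

- If $N=2$, then $Q$ is positive on the line $\xi_1=-\xi_2$.
- If $N=3$, then $w_1+w_3=q(w_2)\ge-1-S$. One of $w_1,w_3$ thus exceeds $-1-S$, so $D=v_1+v_3-2/\lambda>0$. On the plane $\xi_1=-\xi_3$ we have $Q=D\xi_1^2+v_2\xi_2^2$, which suffices if $v_2>0$. If $v_2=0$, then $\det Q=-D\ne0$.
- If $N=4$, we use $q(w)-w\ge1-S\ge-1/3$. It gives
$$w_1+w_4=q(w_2)-w_2+q(w_3)-w_3\ge-2/3.$$
So $v_1,v_4\ge4/3>1+\lambda^{-1}$. On the hyperplane $\xi_2=-\xi_3$ we obtain
$$Q\ge(\xi_1-\xi_2)^2+(\xi_3-\xi_4)^2+c(\xi_1^2+\xi_4^2),$$
which is positive definite.

### 3.6. Continuous limits at the fixed points: case 6

Let $r=r(z_\varepsilon)$. Divide $w$ by $r$ and multiply time by $\omega(z_\varepsilon)$. The functions $e_\varepsilon'(rW)/e_\varepsilon'(r)$ converge to a nondecreasing function $E'(W)$. According as $r/\rho$ tends to $0$, to $s\in(0,\infty)$ or to $\infty$, it is $W$, $\beta(sW)/\beta(s)$, or a step function. Its primitive $E$ with $E(0)=0$ is convex, and positive away from $0$. The limit equations are
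$$\ddot W=E(W),\qquad\ddot\xi=E'(W)\xi,$$
with $W\not\equiv0$. A jump of $E'$ causes no difficulty, since $W$ vanishes at most twice.

Let $\Omega(t)$ be the limit of $\omega/\omega(z_\varepsilon)$. By (3.1), $\Omega\xi^2+\dot\xi^2/\Omega$ is bounded on the maximal interval of existence. Hence so is $\xi\dot\xi$.

At each end of this interval, either $W\to+\infty$, or $W\to0^+$ with zero energy. Near the end, conservation of energy gives $\dot W^2\le CW^2E'(W)$. So $E'(W)\ge c\Omega^2$ there, and
$$\tfrac d{dt}(\xi\dot\xi)=\dot\xi^2+E'(W)\xi^2\ge c\,\Omega\,|\xi\dot\xi|.$$
The integral $\int\Omega\,dt$ diverges at both ends, and $\xi\dot\xi$ is strictly increasing wherever $W>0$. Therefore $\xi\dot\xi<0$ on the final interval where $W\ge0$, and $\xi\dot\xi>0$ on the initial one. This is already a contradiction if $W>0$ throughout.

Otherwise, after a shift of time, $W$ is even and is negative exactly on some $(-t_0,t_0)$. Bounded solutions form a space invariant under reflection, so we may assume that $\xi$ is odd or even. We know that $\xi\dot\xi(t_0)<0$.

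If $\xi$ is odd, it is a multiple of $\dot W$. Then $\dot\xi(t_0)=0$, a contradiction.

If $\xi$ is even, normalize $\xi(0)=1$. We have
$$\tfrac d{dt}(\dot\xi W-\xi\dot W)=\xi\,(WE'(W)-E(W)),$$
and the last factor is nonnegative. If $\xi$ were positive on $[0,t_0]$, this would give $\xi(t_0)\dot W(t_0)\le0$, which is false. So $\xi$ vanishes somewhere in $(0,t_0]$.

The Wronskian $\xi\ddot W-\dot\xi\dot W$ equals $E(W(0))>0$. Hence $\dot\xi<0$ at every zero of $\xi$ in $(0,t_0]$, and also at $t_0$. Thus $\xi(t_0)\le0$ and $\xi\dot\xi(t_0)\ge0$, again a contradiction.

All six cases are impossible, and Proposition 2.1 is proved. ∎

## 4. Excursions and return times

The map is now fixed. Rescaling along points $z_k\to\Sigma$ as in §3.3 and §3.6 gives the flow (3.2) or the flow $\ddot W=W^2/2$.

*Proof of Lemma 2.2.* Near a fixed point $\omega\asymp r^{1/2}$, and the chart is a box with sides of order $r$ and $r^{3/2}$. Near the period two orbit it is a disc of radius of order $\omega$. In these charts $F$, respectively $F^6$, is $\mathrm{id}+O(\omega)$ in $C^2$. This proves the second assertion.

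For the first, it suffices to find $L$ such that every vector in $E^u$ doubles its $*$-norm at some forward intrinsic time at most $L$. The case of $E^s$ is symmetric. Suppose this fails at $z_k$ for $L=k$. Since $R\le1$, (2.5) forces $z_k\to\Sigma$.

In the limit flow, keep the names $\Omega$ and $R$ for the rescaled weights. We obtain a solution of the linearized equation with $\|\xi(t)\|\le2R(t)$ for $t\ge0$. By Proposition 2.1, $\|\xi(t)\|\to\infty$, and every other solution is $O(\|\xi(t)\|)$. Thus $R\to\infty$, and so $\Omega\to\infty$. But the velocity of the flow is a solution, and by homogeneity its norm is of order $\Omega R$. This is a contradiction. ∎

**Lemma 4.1.** *Let $\omega_0$ be small and $\mathcal K=\{\omega\ge\omega_0\}$. The time needed to reach $\mathcal K$ is square integrable on every compact subset of $M$.*

*Proof.* Neither limit flow has a nonzero bounded orbit. So there is $L$ such that, whenever $\omega(z)<\omega_0$, the function $\omega$ doubles within intrinsic time $L$ in the past or in the future.

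Call a maximal orbit segment outside $\mathcal K$ an *excursion*. From any point of it, move to the maximum of $\omega$ within intrinsic time $L$, and repeat. Each new maximum lies outside the previous window, so all moves have the same direction. Thus $\omega$ grows exponentially in intrinsic time, in one of the two directions, until the excursion ends.

It follows that an excursion has length at most $C/\min\omega$, and has boundedly many points in any given compact subset of $M$. Also, $\omega$ stays comparable to its minimum for a fixed fraction of the excursion. The square of the length is therefore at most $C\sum1/\omega$, summed over the excursion. By Kac's decomposition, the integral over $\mathcal K$ of the squared length of the ensuing excursion is at most $C\int\omega^{-1}dm$. This is finite, because $m\{\omega<s\}\le Cs^2$. ∎

*Proof of Proposition 2.3.* We use standard curves, as in [Do, DS]. Assume $\Pi\subset\mathcal K$, and fix $\eta$ much smaller than the sides of $\Pi$. Iterate an unstable segment of $\Pi$, halving its pieces whenever their $*$-length exceeds $\eta$. By Lemma 2.2 the pieces have $*$-length at least $c\eta$. By bounded distortion, the conditional measures on them are uniformly comparable to normalized length.

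There is $C_1$ such that, for two points on a local stable curve, the values of $\omega$ along their forward orbits differ by a factor at most $C_1$. Call a piece *central* if it meets $\{\omega\ge\omega_0/C_1\}$. The local stable curves through a central piece $\Gamma$ fill a box. This box lies in a fixed compact subset of $M$ and contains a disc of fixed radius.

Since $F$ is mixing, there is $N_0$, independent of $\Gamma$, such that for all $n\ge N_0$ the $n$-th image of the box meets the middle part of $\Pi$. For $N_0$ large, stable contraction shows that some piece of $F^n\Gamma$ then lies in $\Pi$. Put $N=N_0+T$. Whatever the current time, with conditional probability at least some $p>0$ the point enters such a piece within $N$ steps, at a time which is a multiple of $T$.

If it does not, we wait after these $N$ steps until its piece is central again. This happens no later than the next visit to $\mathcal K$ of any point of its stable curve in the box. By absolute continuity and Lemma 4.1, the duration of one attempt has conditional second moment bounded uniformly in $\Gamma$. Minkowski's inequality gives
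$$\|\tau\|_{L^2}\le C\sum_{j\ge0}(1-p)^{j/2}<\infty.\qquad∎$$

## Appendix A. Proof of Corollary 1.5

Take $\mu=1/2$, $f=0$, and an admissible trigonometric polynomial. The map $G=F^2-(0,1)$ is exact, but $\partial x_2/\partial y_0=v_1$ is not everywhere positive. We correct this by a change of coordinates.

As $\varepsilon\to0$ we have, uniformly over all orbits,
$$-o(1)\le v_n\le5,\qquad v_{-1}+v_1+v_3\ge c>0.\tag{A.1}$$
Only the last inequality needs proof. If it failed, one of the limit potentials of Section 3 would vanish at three sites $n-2,n,n+2$. We check that this cannot happen.

- In case 1, a zero lies in a string BB or CBC. At distance two from it there is an A site, or a C site with potential at least $4/3$.
- In case 3, $v_n=0$ gives $u_n\le-S$ and $u_{n-1}+u_{n+1}=1$. One of $u_{n\pm2}$ is then at least $S-h(1/2)>0$.
- In case 4 we would have $N\ge5$.
- In the remaining cases, and on $\Sigma$, the limit potential is at least $1$.

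Define $X=x_0-\eta\,(\varphi(x_1)+\varphi(x_{-1}))$. Relative to the area form $dx_n\wedge dx_{n+1}$, we have $dx_0\wedge dx_2=v_1$, $dx_{-1}\wedge dx_2=v_0v_1-1$ and $dx_0\wedge dx_3=v_1v_2-1$. Therefore
$$\frac{dX\wedge d(X\circ G)}{dx_0\wedge dx_1}=v_1\,(1+O(\eta))+\eta\,(v_{-1}+v_3)+O(\eta^2),$$
with constants independent of $\varepsilon$. By (A.1) this is positive if we first take $\eta$ small and then $\varepsilon$ small.

The function $X$ is $C^1$-close to $x_0$, so it is an analytic fibration of $\mathbb T^2$ by nearly vertical circles. Compose it with an analytic circle diffeomorphism so that it sends area to Lebesgue measure. All orbits of its Hamiltonian flow then have period one. Let $Y$ be the flow time, measured upwards from $\{y=0\}$.

Then $(X,Y)$ are analytic area-preserving coordinates on the cylinder. They commute with the unit vertical translation, and $Y-y$ is bounded. In these coordinates $G$ is exact and $\partial(X\circ G)/\partial Y>0$. The remaining assertions follow from Corollary 1.4. ∎
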